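# Analytic wall-crossing data are resurgent: a proof of the Kontsevich–Soibelman conjecture, including the 2d–4d case

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich and Soibelman attach to analytic stability data a nonlinear holomorphic fibre bundle over a disc. They conjecture that the Taylor series of every holomorphic section is resurgent. We prove this, with no genericity assumption and allowing dense Stokes rays. We also show that all singularities are simple, that the alien derivatives are the stability data, and that the series is Borel summable outside a set of directions of Hausdorff dimension zero. We then decide when analyticity is equivalent to exponential growth of the stability data. The results hold for arbitrary fibres, so they cover coupled 2d–4d systems and the extended tropical vertex group.

## 1. Introduction

Wall-crossing formulas are identities between formal automorphisms. Chan, Leung and Ma [CLM] realised them by formal deformations of complex manifolds. Fantini [Fa] realised a class of the 2d–4d formulas of Gaiotto, Moore and Neitzke [GMN] by formal deformations of holomorphic pairs. Beyond formal series, one expects these automorphisms to be the Stokes automorphisms of resurgent series, with the BPS invariants as Stokes constants.

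Kontsevich and Soibelman made this expectation precise in [KS22]. They define *analytic* stability data on the Lie algebra of vector fields on a torus. They conjugate the wall-crossing automorphisms by $e^{-Z/t}$, where $Z$ is the central charge, and use them to glue a bundle $\mathcal F$ near $t=0$. This bundle has a canonical formal trivialisation at $t=0$.

**Conjecture** ([KS22, Conjecture 4.2.1]). *Let $s(t)$ be a germ at $0$ of an analytic section of $\mathcal F$, and let $\chi$ be a character of the torus. In the canonical formal trivialisation, the Taylor series of $\chi(s(t))$ is resurgent.*

The introduction of [KS22] also suggests that analyticity is equivalent to an exponential bound on the stability data.

**Previous results.**

- In [KS22] it is proved that analyticity is preserved by factorisation and by deformation of $Z$. The conjecture is checked against examples: Écalle–Voronin theory, WKB series and exponential integrals. Exponential integrals are developed further in [KS24], where the general statement remains an expectation.
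- The associated Riemann–Hilbert problem has been solved explicitly for finite uncoupled data [Br, Ba].
- The Borel plane has been analysed for the resolved conifold [ASTT] and for fibre classes of elliptic threefolds [BT]. The latter paper obtains summability in almost all directions. In both cases the data are uncoupled, so the automorphisms commute.
- In the related setting of general Joyce structures, Tulli [Tu] proved in 2026 that the Borel transforms converge near the origin. He left their continuation open.
- For Hamiltonian data, an exponential bound implies convergence of the automorphisms [Br, Appendix B].

**New results.** Theorem A proves the conjecture and determines the resurgent structure. Theorem B constructs sections from a convergent Maurer–Cartan element. Theorem C settles the growth question. The suggested equivalence always holds for the ray automorphisms. It holds for their logarithms when the data are generic, and it can fail otherwise.

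The proof has three steps. A factorisation in a Wiener algebra gives bounds that are uniform over all sectors. These bounds let us invert the Laplace transform on every ray, even when Stokes rays are dense. Finally we treat all functions on the fibre at once, which makes the jumps linear, so that no convolution estimates are needed.

Several tools are classical. The factorisation is modelled on Wiener–Hopf factorisation, and the inversion on the Nevanlinna–Sokal theorem [So]. Filtering singularities by path length comes from [CNP, KaS].

## 2. Definitions and statements

### 2.1 Stability data

Let $\Gamma$ be a lattice of finite rank, $Z:\Gamma\to\mathbb C$ a homomorphism, and $Y$ a complex manifold of dimension $N$. *Stability data* $(Z,a)$ consist of holomorphic vector fields $a_\gamma$ on $Y$, for $\gamma\in\Gamma\setminus0$. Their support $S=\{\gamma:a_\gamma\neq0\}$ must satisfy the *support property*: for some norm on $\Gamma\otimes\mathbb R$,
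$$\|\gamma\|\le |Z(\gamma)|\qquad(\gamma\in S).$$
These are stability data in the sense of [KS08] on the graded Lie algebra $\bigoplus_\gamma q^\gamma\,\mathrm{Vect}(Y)$. We assume $S\ne\emptyset$.

The main case is the following. Let $\mathbb T$ be an algebraic torus and $\gamma\mapsto x^\gamma$ a homomorphism from $\Gamma$ to its characters. The data are of *2d–4d type* if $Y=\mathbb T\times\mathbb C^d$ and
$$a_\gamma=x^\gamma\Big(\partial_{n_\gamma}+\sum_{i,j}(A_\gamma)_{ij}\,v_i\partial_{v_j}\Big),\qquad A_\gamma\in\mathfrak{gl}_d .$$
Here $\partial_n$ is an invariant vector field on $\mathbb T$, with $\partial_nx^\gamma=\langle\gamma,n\rangle x^\gamma$.

- Taking $d=0$ and $\mathbb T=\mathrm{Hom}(\Gamma,\mathbb C^*)$ gives the setting of [KS22].
- Imposing $\langle\gamma,n_\gamma\rangle=0$ gives the extended tropical vertex algebra of [Fa].
- The $S$- and $K$-factors of [GMN] have this form once the charge lattice is enlarged by one generator for each vacuum $v_i$.

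We call such data *generic* if $\langle\gamma',n_\gamma\rangle=0$ whenever $\gamma,\gamma'\in S$ have central charges on the same ray, including when $\gamma=\gamma'$. For Hamiltonian data and for the extended tropical vertex, this holds away from the walls of marginal stability.

### 2.2 Analytic data

Angles are read modulo $2\pi$, and are lifted to nearby real numbers when they are compared. Put $X_\theta=\sum_{\arg Z(\gamma)=\theta}q^\gamma a_\gamma$.

Let $I$ be an interval of length less than $\pi$, possibly a point. Let $M_I$ be the monoid generated by the $\gamma\in S$ with $\arg Z(\gamma)\in I$. The product of the operators $\exp X_\theta$ over $\theta\in I$, with larger angles on the left, is an automorphism of $\mathcal O(Y)[[M_I]]$.

Fix $y_0\in Y$ and coordinates centred at $y_0$. Let $B_r$ be the polydisc of radius $r$, and use the maximum norm on $\mathbb C^N$. The automorphism above is $f\mapsto f\circ g_I$ for a formal map
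$$g_I(y)=y+\sum_{\gamma\in M_I\setminus0}q^\gamma g_{I,\gamma}(y).$$
If $I=I'\sqcup I''$ with $I'$ below $I''$, then $g_I=g_{I'}\circ g_{I''}$. We write $g_\theta$ for $g_{\{\theta\}}$.

A formal map $y+\sum q^\gamma g_\gamma$ is *$(r,C)$-bounded* if $\sup_{B_r}|g_\gamma|\le C^{\|\gamma\|}$ for all $\gamma\neq0$. It is *convergent* if this holds for some $r$ and $C$.

The data are *analytic* at $y_0$ if finitely many intervals $I$ with $g_I$ convergent cover the circle. They are *exponentially bounded* if $\sup_{B_r}|a_\gamma|\le C^{\|\gamma\|}$ for some $r,C$ and all $\gamma$. For data of 2d–4d type neither notion depends on $y_0$.

### 2.3 Sections

A *side* is a symbol $\theta^-$ or $\theta^+$, thought of as lying just below or just above its *angle* $\theta$. Two sides $\sigma<\tau$ bound an interval $I$. For example, $\theta^-$ and $\theta^+$ bound $\{\theta\}$. Put
$$g_{\sigma\tau}=g_I,\qquad g_{\tau\sigma}=g_I^{-1},\qquad g_{\sigma\sigma}=\mathrm{id},\qquad M_{\sigma\tau}=M_{\tau\sigma}=M_I .$$
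Then $g_{\sigma\tau}\circ g_{\tau\upsilon}=g_{\sigma\upsilon}$ whenever the three angles lie in an interval of length less than $\pi$. Let $G_{\sigma\tau}(z,y)$ be the result of substituting $q^\gamma=e^{-Z(\gamma)z}$ in $g_{\sigma\tau}$.

A *section through $y_0$* consists of the following.

- Finitely many open sectors $U_j$ covering a punctured disc around $t=0$.
- Sides $\sigma_j$ whose angles $\theta_j$ satisfy $|\arg t-\theta_j|\le\pi/2-\delta$ on $U_j$, for some $\delta>0$.
- Holomorphic maps $s_j:U_j\to Y$ tending to $y_0$ as $t\to0$, such that
$$s_j(t)=G_{\sigma_j\sigma_k}(1/t,s_k(t))\qquad\text{for small }t\in U_j\cap U_k .$$

For analytic data the right side converges (§3.1). We check in §3.2 that these definitions cover those of [KS22]. The opposite conventions for the order of products or the sign of the exponent replace $a$ by $-a$ or $t$ by $-t$.

### 2.4 The theorems

The Borel transform of $\tilde f=\sum_{n\ge0}c_nt^n$ is $\hat f(\zeta)=\sum_{n\ge1}c_n\zeta^{n-1}/(n-1)!$. The series $\tilde f$ is *resurgent* if $\hat f$ converges near $0$ and is endlessly continuable. This means that for each $L$ there is a finite set such that $\hat f$ continues along every path of length at most $L$ that starts at $0$ and then avoids that set.

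A singularity at $\omega$ is *simple* if it has the form
$$\frac{b_0}{2\pi i(\zeta-\omega)}+\hat b(\zeta-\omega)\,\frac{\log(\zeta-\omega)}{2\pi i}+\text{holomorphic}\tag{1}$$
for a series $\tilde b=\sum b_nt^n$ with convergent Borel transform $\hat b$.

Continue $\hat f$ along the segment $[0,\omega)$, passing to the right of the earlier singular points. If the result has the form (1), put $\Delta^+_\omega\tilde f=\tilde b$. Écalle's *alien derivatives* $\Delta_\omega$ are defined on each ray by
$$\sum_\omega e^{-\omega/t}\Delta_\omega=\log\Big(1+\sum_\omega e^{-\omega/t}\Delta^+_\omega\Big);$$
see [Ec, MS].

Finally, put
$$\Omega_L=\Big\{Z(\gamma_1)+\dots+Z(\gamma_k):\ k\ge0,\ \gamma_i\in S,\ \sum_i|Z(\gamma_i)|\le L\Big\}.$$
Each $\Omega_L$ is finite by the support property. Their union may be dense in $\mathbb C$.

**Theorem A (resurgence).** *Let $(Z,a)$ be analytic at $y_0$. Let $(s_j)$ be a section through $y_0$, and $f$ a holomorphic germ at $y_0$. The functions $f(s_j(t))$ have a common asymptotic expansion $\tilde f$, and $\tilde f$ is resurgent. More precisely:*

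1. *The germ $\hat f$ continues along every $1$-Lipschitz path $p:[0,L]\to\mathbb C$ with $p(0)=0$ and $p(\ell)\notin\Omega_\ell$ for $0<\ell\le L$.*
2. *If this condition holds for $0<\ell<L$, the continuation has at most a simple singularity at $p(L)$.*
3. *For every $\omega\ne0$,*
$$\Delta_\omega\tilde f=\sum_{Z(\gamma)=\omega}\widetilde{a_\gamma f}.$$
4. *There is a set of directions of Hausdorff dimension zero, depending only on $Z$ and $S$, with the following property. For $\theta$ outside this set and $\mathrm{Re}(e^{i\theta}/t)$ large, the Borel sum*
$$c_0+\int_0^{e^{i\theta}\infty}e^{-\zeta/t}\hat f(\zeta)\,d\zeta$$
*converges absolutely. On $U_j$ it equals $f\big(G_{\theta^+\sigma_j}(1/t,s_j(t))\big)$.*

Taking $Y$ to be a torus and $f$ a character gives the conjecture. If $Z$ is injective on $S$, part 3 recovers each $a_\gamma(y_0)$ from the Taylor series of a single section.

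**Theorem B (existence).** *Let $(Z,a)$ be analytic at $y_0$. For every holomorphic germ $h:(\mathbb C,0)\to(Y,y_0)$ and every $k\ge1$, there is a section with $s_j(t)=h(t)+O(t^k)$.*

**Theorem C (growth).**

1. *The data are analytic if and only if all the ray maps $g_\theta$ are $(r,C)$-bounded with the same $r$ and $C$.*
2. *Exponentially bounded data are analytic.*
3. *Generic analytic data of 2d–4d type are exponentially bounded.*
4. *Part 3 fails without genericity, even for Hamiltonian vector fields on a torus.*
5. *Analyticity is locally constant on the space of stability data.*

For vector fields on a torus, part 5 is the main theorem of [KS22]. Parts 2, 3 and 5 give the following.

**Corollary D.** *Suppose that one member of a connected continuous family of data of 2d–4d type is exponentially bounded. Then Theorems A and B apply to every member, and every generic member is exponentially bounded.*

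This covers any family with a chamber of finite BPS spectrum. Examples are the Donaldson–Thomas data of acyclic quivers, and the scattering of two $S$- or $K$-walls in [Fa].

For $a_\gamma=-\mathrm{DT}(\gamma)\{x^\gamma,\cdot\}$, the maps $e^{-Z/t}s_j(t)$ are the solutions near $t=0$ of the jump and limit conditions in Bridgeland's Riemann–Hilbert problem [Br]. So for every convergent BPS structure such local solutions exist, and all of them have resurgent expansions. We do not address his growth condition at $t=\infty$.

## 3. Uniform factorisation

### 3.1 The basic estimates

Fix $c>0$, a submonoid $M\subset\Gamma$, and a linear form $\lambda$ with $c\|\gamma\|\le\lambda(\gamma)\le\|\gamma\|/c$ on $M$. Formal maps supported in $M$ form a group under composition. A subset of $M\setminus 0$ that is closed under addition defines a subgroup.

For $R>0$ define
$$\Big\|\sum q^\gamma u_\gamma\Big\|_r=\sum_{\gamma\in M}e^{-R\lambda(\gamma)}\sup_{B_r}|u_\gamma| .$$
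On scalar series this is a Banach algebra norm.

Expand $w(y+u)=\sum_\alpha\partial^\alpha w\cdot u^\alpha/\alpha!$. Cauchy's inequality gives $\|\partial^\alpha w/\alpha!\|_r\le r^{-|\alpha|}\|w\|_{2r}$. Hence, if $\|u\|_r,\|u'\|_r\le r/2$,
$$\|w(y+u)\|_r\le2^N\|w\|_{2r},\qquad \|w(y+u)-w(y+u')\|_r\le\frac{N2^{N+1}}{r}\|w\|_{2r}\|u-u'\|_r.\tag{2}$$
Given $r$ and $C$, we choose $R$ so large that
$$\varepsilon:=\sum_{\gamma\in\Gamma\setminus0}C^{\|\gamma\|}e^{-Rc\|\gamma\|}\le\frac{r}{N2^{N+2}} .\tag{3}$$
Then $\|g-y\|_{2r}\le\varepsilon$ for every $(2r,C)$-bounded map $g$.

**Lemma 1.** *There is a constant $C'$, depending only on $r,C,c,N$ and the normed lattice, with the following properties.*

(a) *Let $M\setminus0=M'\sqcup M''$, with both parts closed under addition. Every formal map $g$ factors uniquely as $g'\circ g''$, with supports in $M'$ and $M''$. If $g$ is $(2r,C)$-bounded, then $g'$ and $(g'')^{-1}$ are $(r,C')$-bounded.*

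(b) *The inverse of a $(2r,C)$-bounded map, and the composite of two such maps, are $(r,C')$-bounded.*

(c) *If $g$ is $(2r,C)$-bounded, the coefficient of $q^\gamma$ in $f\circ g$ is bounded on $B_r$ by $2^NC'^{\|\gamma\|}\sup_{B_{2r}}|f|$.*

*Proof.* (a) Write $g=y+w$ and $(g'')^{-1}=y+u$. Then $g'=y+u+w(y+u)$. Let $\Pi$ be the projection onto the monomials in $M''$. The support conditions are equivalent to
$$u=-\Pi\,w(y+u).$$
By induction on $\lambda(\gamma)$, this equation has a unique formal solution.

The projection $\Pi$ has norm at most $1$, whatever $M''$ is. By (2) and (3), the right side is a contraction of the ball $\|u\|_r\le r/2$. So the solution lies in this ball, and $\|g'-y\|_r\le r$. A series of norm at most $r$ has coefficients at most $re^{R\|\gamma\|/c}$, which proves (a).

For inverses, take $M''=M\setminus0$ in (a). The claims about composites and about $f\circ g$ follow from the first inequality in (2). ∎

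**Proposition 2.** *Let the data be analytic and let $\delta>0$. There are $r,C$ such that $g_I$ and $g_I^{-1}$ are $(2r,C)$-bounded for every interval $I$ of length at most $\pi-\delta$.*

*Proof.* Let $\varphi$ be the midpoint of $I$, and put $\lambda=\mathrm{Re}(e^{-i\varphi}Z)$. Then $\lambda(\gamma)\ge\sin(\delta/2)\|\gamma\|$ on $M_I$. So $c$ can be chosen independently of $I$.

Let $J$ be one of the finitely many intervals in the definition of analyticity. Cutting $J$ at a side splits $M_J\setminus0$, according to $\arg Z$, into two sets closed under addition. The corresponding factors of $g_J$ are the maps of the two subintervals. Applying Lemma 1 to two cuts bounds the maps of all subintervals of $J$, uniformly.

Every $I$ is a disjoint union of a bounded number of such subintervals. Now apply Lemma 1(b). The radius is halved only a bounded number of times. ∎

We record how to evaluate these series. Let $\sigma,\tau$ have angles $\alpha,\beta$ with $|\alpha-\beta|<\pi$. A unit vector between $e^{i\alpha}$ and $e^{i\beta}$ is a nonnegative combination of them, with coefficients summing to at least $1$. The support property therefore gives
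$$\mathrm{Re}(e^{i\alpha}z),\ \mathrm{Re}(e^{i\beta}z)\ge R'>0\quad\Longrightarrow\quad|e^{-Z(\gamma)z}|\le e^{-R'\|\gamma\|}\quad(\gamma\in M_{\sigma\tau}).\tag{4}$$

Suppose that $|\alpha-\beta|\le\pi-\delta$ and $R'$ is large. Then $G_{\sigma\tau}(z,y)$ converges on $B_{2r}$, and $G_{\sigma\tau}(z,y)-y$ is exponentially small in $R'$.

Moreover, $q^\gamma\mapsto e^{-Z(\gamma)z}$ is a continuous homomorphism on the Banach algebra above, so it commutes with the substitutions in (2). Hence
$$G_{\sigma\tau}(z,G_{\tau\upsilon}(z,y))=G_{\sigma\upsilon}(z,y)\qquad(y\in B_r)\tag{5}$$
whenever the three angles lie in an interval of length $\pi-\delta$ and each of them satisfies $\mathrm{Re}(e^{i\theta}z)\ge R'$. The required size of $R'$ does not depend on the sides.

### 3.2 Comparison with Kontsevich–Soibelman

In [KS22], stability data are represented using a cyclic cover by open sectors $V_j=(\alpha_j,\beta_j)$, $j\in\mathbb Z/m$. These have opening at most $\pi$ and satisfy $\alpha_j\le\alpha_{j+1}<\beta_j\le\beta_{j+1}$. For each $j$ one has a formal map $g_j$, supported in a closed convex cone whose nonzero vectors have central charge in $V_j$. Moving a factor supported over $V_j\cap V_{j+1}$ from the right of $g_j$ to the left of $g_{j+1}$ does not change the data.

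The data are analytic in their sense if the $g_j$ can be chosen convergent. The bundle is glued by $s_j=G_j(1/t,s_{j+1})$, near a direction in which $e^{-\omega/t}$ decays for all $\omega\in V_j$.

We reduce such a representative to the form used in §2. The *move at $j$* factors $g_j=g_j'\circ h$, with $g_j'$ supported over $(\alpha_j,\alpha_{j+1}]$ and $h$ over $(\alpha_{j+1},\beta_j)$. It then replaces $(g_j,g_{j+1})$ by $(g'_j,h\circ g_{j+1})$.

By Lemma 1, a move preserves convergence. It replaces $s_{j+1}$ by its image under $h$, evaluated at $q^\gamma=e^{-Z(\gamma)/t}$. This change is exponentially small, so asymptotic expansions are unaffected.

Perform the moves at $j=1,2,3,\dots$, continuing round the circle with lifted angles. After the first $m$ moves, only $g_{m+1}$ can have support outside its interval $(\alpha_{m+1},\alpha_{m+2}]$. From then on, the factor passed along is supported below $\beta_{m+1}$. It is therefore trivial once $\alpha_{j+1}\ge\beta_{m+1}$.

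At that point $g_j=g_{(\alpha_j,\alpha_{j+1}]}$ for every $j$. These maps are supported over closed subsectors of the $V_j$. So we may take $\sigma_j=(\alpha_j+\epsilon)^+$ with $\epsilon$ small, and we obtain analytic data and a section in the sense of §2. Conversely, our maps $g_I$, for a finite partition of the circle, form a representative in their sense.

### 3.3 Proof of Theorem C

**Part 1.** One direction is Proposition 2. For the other, suppose that every $g_\theta=y+w_\theta$ is $(2r,C)$-bounded, and let $I$ have length $\pi/2$. Different rays involve different monomials, so $\sum_{\theta\in I}\|w_\theta\|_{2r}\le\varepsilon$.

Write a finite product $g_{\theta_k}\circ\dots\circ g_{\theta_1}$ as $y+u_k$. Then $u_k=u_{k-1}+w_{\theta_k}(y+u_{k-1})$. By (2) and induction,
$$\|u_k\|_r\le2^N\sum_{i\le k}\|w_{\theta_i}\|_{2r}\le r/2 .$$
Each coefficient of $g_I$ is a coefficient of such a finite product. So $g_I$ is convergent.

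**Part 2.** Suppose $\sup_{B_{2r}}|a_\gamma|\le C^{\|\gamma\|}$. Then $\|X_\theta\|_{2r}\le\varepsilon$. By (2), the Banach space differential equation $\dot u=X_\theta(y+u)$, $u(0)=0$, has a solution up to time $1$ in the ball of radius $r/2$. Coefficient by coefficient it is the formal flow, so $g_\theta=y+u(1)$. Now apply part 1.

**Part 3.** By genericity, $X_\theta$ annihilates every $x^\gamma$ that occurs in it. Writing $v$ as a row vector, we get
$$g_\theta(\log x,v)=\Big(\log x+\sum q^\gamma x^\gamma n_\gamma,\ \ v\,E_\theta\Big),\qquad E_\theta=\exp\sum q^\gamma x^\gamma A_\gamma ,$$
where the sums run over $\arg Z(\gamma)=\theta$.

Evaluate at the base point, where $|x^\gamma|^{\pm1}$ grows at most exponentially in $\|\gamma\|$. Part 1 bounds the $n_\gamma$ exponentially. With Cauchy's inequality in $v$, it also bounds the coefficients of $E_\theta$, uniformly in $\theta$.

Take $\lambda=\mathrm{Re}(e^{-i\theta}Z)$ and use the operator norm on matrices. For some $R$ independent of $\theta$ we have $\|E_\theta-1\|\le1/2$. Hence $\|\log E_\theta\|\le1$, which bounds the $A_\gamma$ exponentially.

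**Part 4.** We suppress $q$. The part of $\log(e^Ue^W)$ that is linear in $W$ is $b(\mathrm{ad}\,U)W$, where
$$b(u)=\frac{u}{1-e^{-u}}=\sum_k \mathsf B_k\frac{u^k}{k!}.$$
For even $k$, the Bernoulli numbers satisfy $|\mathsf B_k|\sim2\,k!/(2\pi)^k$. In both examples below there is one active ray, with automorphism $e^Ue^W$. The data are analytic by part 2 and Lemma 1(b).

First let $\Gamma=\mathbb Z^2$, $U=x_1^2\partial_{x_1}$ and $W=x_1x_2\partial_{x_2}$, with any $Z$ such that $Z(1,0)\ne0$. The fields $(\mathrm{ad}\,U)^kW=k!\,x_1^{k+1}x_2\partial_{x_2}$ commute. So
$$\log(e^Ue^W)=U+\sum_k\mathsf B_k\,x_1^{k+1}x_2\partial_{x_2},$$
which is not exponentially bounded. This is the familiar divergence of the logarithm of a parabolic germ [Ec].

For a Hamiltonian example, let $\Gamma=\mathbb Z^3$, with $\{x_1,x_2\}=x_1x_2$ and $x_3$ central. Let $Z$ be real and positive on the basis. Take
$$U=\{x_1,\cdot\},\qquad W=\Big\{x_3\sum_{k\ge1}x_2^k,\ \cdot\Big\}.$$
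The part of the Hamiltonian of $\log(e^Ue^W)$ that is linear in $x_3$ is $x_3\sum_kx_2^k\,b(kx_1)$. Its coefficient of $x_1^kx_2^kx_3$ is $\mathsf B_kk^k/k!$. For even $k$ this has size about $2(k/2\pi)^k$, which is not exponentially bounded.

**Part 5.** Cover the circle by finitely many closed intervals $I$ of length $\pi/8$. Let $2I$ and $4I$ be the concentric intervals of twice and four times that length.

The topology on stability data has the following description [KS22, §2.5]. Data $(Z',a')$ near $(Z,a)$ are obtained by keeping the sector products fixed and refactoring them according to $\arg Z'$. Thus
$$g_{4I}=h_-\circ g'_{2I}\circ h_+ ,$$
where $g'_{2I}$ belongs to $(Z',a')$, and $h_-$ and $h_+$ are supported where $\arg Z'$ is below and above $2I$. If $(Z,a)$ is analytic, Lemma 1 shows that $g'_{2I}$ is convergent.

Conversely, suppose $(Z',a')$ is analytic. For $Z'$ close to $Z$, the arguments of $Z$ and $Z'$ differ by less than $\pi/16$ on $M_{4I}\setminus0$. So $h_-$ and $h_+$ are supported where $\arg Z$ is below and above $I$. By uniqueness of factorisation, $g_I$ is the middle factor of $g'_{2I}$ when that map is cut at the ends of $I$ according to $\arg Z$. It is convergent by Lemma 1. ∎

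## 4. From a section to functions on all rays

Fix a section, with its constant $\delta$, and take $r,C$ from Proposition 2. Let $\mathcal O$ be the space of functions holomorphic near the closure of $B_{2r}$. Shrink $r$ so that this closure lies in the chart and the given germ belongs to $\mathcal O$. We treat all $f\in\mathcal O$ together.

Write
$$f\circ g_{\sigma\tau}=\sum_{\gamma\in M_{\sigma\tau}}q^\gamma\,T^\gamma_{\sigma\tau}f,\qquad T^0_{\sigma\tau}=\mathrm{id}.$$
The $T^\gamma_{\sigma\tau}$ are differential operators with holomorphic coefficients, so they preserve $\mathcal O$. By Lemma 1(c),
$$\sup_{B_r}|T^\gamma_{\sigma\tau}f|\le C_f\,C_1^{\|\gamma\|}\tag{6}$$
for all sides at most $\pi/2$ apart. Here $C_f$ and $C_1$ are independent of the sides, and $C_1$ is independent of $f$.

For a side $\sigma$ of angle $\theta$, put $H_\sigma=\{z:\mathrm{Re}(e^{i\theta}z)\ge R\}$. From now on $R$ is a fixed large number, with $e^R>C_1$.

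**Lemma 3.** *For $R$ large, independently of $\sigma$, the formula*
$$y_\sigma(z)=G_{\sigma\sigma_j}(z,s_j(1/z))\qquad(1/z\in U_j)$$
*defines a holomorphic map from a neighbourhood of $H_\sigma$ to $B_r$. Put $F^f_\sigma=f\circ y_\sigma$. If $\sigma,\tau$ are at most $\pi/2$ apart, then*
$$F^f_\sigma(z)=\sum_{\gamma\in M_{\sigma\tau}}e^{-Z(\gamma)z}\,F_\tau^{T^\gamma_{\sigma\tau}f}(z)\qquad(z\in H_\sigma\cap H_\tau),\tag{7}$$
*with absolute and uniform convergence.*

*Proof.* Let $z\in H_\sigma$ and $t=1/z\in U_j$. Then $|\arg t-\theta|<\pi/2$, so $|\theta-\theta_j|<\pi-\delta$. Also $|z|\ge R$, so $\mathrm{Re}(e^{i\theta_j}z)\ge R\sin\delta$.

Thus (4) and (5) apply with $R'=R\sin\delta$. For large $R$ the formula converges and takes values in $B_r$. By (5) it does not depend on $j$. The same argument with $R-1$ gives a neighbourhood of $H_\sigma$.

Equation (5) also gives $y_\sigma=G_{\sigma\tau}(z,y_\tau)$ on $H_\sigma\cap H_\tau$. Applying $f$ gives (7). The convergence follows from (4) and (6). ∎

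For $\zeta$ on the line $e^{i\theta}\mathbb R$, define
$$\Phi^f_\sigma(\zeta)=\frac1{2\pi i}\int_{\partial H_\sigma}e^{\zeta z}F^f_\sigma(z)\,\frac{dz}{z^2},$$
where the contour runs in the direction $ie^{-i\theta}$. Since $F^f_\sigma$ is bounded, $\Phi_\sigma^f$ is continuous and
$$|\Phi^f_\sigma(\zeta)|\le\frac{e^{R|\zeta|}}{2R}\sup_{B_r}|f| .\tag{8}$$
Closing the contour inside $H_\sigma$ shows that $\Phi_\sigma^f=0$ on $e^{i\theta}\mathbb R_{\le0}$. By Fubini's theorem and Cauchy's formula,
$$F^f_\sigma(z)=z^2\int_0^{e^{i\theta}\infty}e^{-\zeta z}\,\Phi^f_\sigma(\zeta)\,d\zeta\qquad(z\in\operatorname{int}H_\sigma).\tag{9}$$

Put $\Lambda_\theta=Z(M_{\{\theta\}})$ and $\Lambda=\bigcup_\theta\Lambda_\theta$. Each $\Lambda_\theta$ is a monoid contained in $e^{i\theta}\mathbb R_{\ge0}$. Every $\eta\in\Lambda$ lies in $\Omega_{|\eta|}$, so $\Lambda$ is closed and discrete.

Let $T^\eta_\pm$ be the sum of the coefficients of the $q^\gamma$ with $Z(\gamma)=\eta$ in $\exp(\mp X_\theta)$. Apply (7) to the two sides of $\theta$ and integrate term by term. This gives the **jump formula**
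$$\Phi^f_{\theta^\pm}(\zeta)=\sum_{\eta\in\Lambda_\theta,\ |\eta|<|\zeta|}\Phi^{T^\eta_\pm f}_{\theta^\mp}(\zeta-\eta)\qquad(\zeta\in e^{i\theta}\mathbb R_{>0}).\tag{10}$$
The sum is finite.

## 5. Holomorphy in the Borel plane

So far we have one function on each side of each ray. The next lemma shows that they fit together holomorphically. The sector in it may contain a dense set of active rays.

**Lemma 4.** *Let $\sigma<\tau$ have angles $\alpha<\beta\le\alpha+\pi/2$, and put $\varphi=(\alpha+\beta)/2$. Let $L>0$. Suppose that $\mathrm{Re}(e^{-i\varphi}Z(\gamma))\ge L$ for every $\gamma\in S$ with argument between $\sigma$ and $\tau$. Let*
$$K=\{\rho e^{i\theta}:\ \rho\ge0,\ \alpha\le\theta\le\beta,\ \rho\cos(\theta-\varphi)\le L\}.$$
*There is a continuous function on the triangle $K$, holomorphic in its interior, that agrees with $\Phi^f_\upsilon$ on the ray of $\upsilon$ for every side $\sigma\le\upsilon\le\tau$.*

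*Proof.* We omit $f$. Let $z_0$ be the common point of $\partial H_\sigma$ and $\partial H_\tau$. It lies in $H_\upsilon$ for all $\sigma\le\upsilon\le\tau$. For a unit vector $u$, write
$$J(u,F)=\frac1{2\pi i}\int_{z_0}^{z_0+u\infty}e^{\zeta z}F(z)\,\frac{dz}{z^2}.$$
By Cauchy's theorem, $J(u,F)$ does not change when $u$ rotates through a sector on which $e^{\zeta z}F(z)$ is holomorphic and bounded.

We claim that the required function is
$$\Psi(\zeta)=J(ie^{-i\alpha},F_\sigma)-J(-ie^{-i\beta},F_\tau)+J(e^{-i\varphi},F_\tau-F_\sigma).$$

For $\zeta\in K$, the factor $e^{\zeta z}$ is uniformly bounded on the first two contours. On the third contour we use the inequality
$$\mathrm{Re}\big((\zeta-Z(\gamma))e^{-i\varphi}\big)\le0\qquad(\gamma\in M_{\sigma\tau}\setminus0).$$
Together with (7), (6), and (4) at $z_0$, it shows that $e^{\zeta z}(F_\tau-F_\sigma)$ is uniformly bounded there. So $\Psi$ is continuous on $K$ and holomorphic inside.

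Now let $\upsilon$ have angle $\theta$, and let $\zeta=\rho e^{i\theta}\in K$. Shifting $\partial H_\upsilon$ so that it passes through $z_0$ gives
$$\Phi_\upsilon(\zeta)=J(ie^{-i\theta},F_\upsilon)-J(-ie^{-i\theta},F_\upsilon).$$
In the first term write $F_\upsilon=F_\sigma+(F_\upsilon-F_\sigma)$. We rotate the two parts in opposite directions.

*The part $F_\sigma$.* For $\theta'\in[\alpha,\theta]$, the ray from $z_0$ in the direction $ie^{-i\theta'}$ lies in $H_\sigma$. Also $\mathrm{Re}(\zeta ie^{-i\theta'})=-\rho\sin(\theta-\theta')\le0$. So this part can be rotated to $ie^{-i\alpha}$.

*The part $F_\upsilon-F_\sigma$.* Consider $z=z_0+w$, with $w$ in the convex cone spanned by $ie^{-i\theta}$ and $e^{-i\varphi}$. Such $z$ lie in $H_\sigma\cap H_\upsilon$. Let $\gamma\in M_{\sigma\upsilon}\setminus0$. We claim that $\mathrm{Re}((\zeta-Z(\gamma))w)\le0$, and it suffices to check the two edges of the cone. The edge $e^{-i\varphi}$ was treated above. At $w=ie^{-i\theta}$ the value is $-|Z(\gamma)|\sin(\theta-\arg Z(\gamma))\le0$. Therefore
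$$|e^{\zeta z}(F_\upsilon-F_\sigma)(z)|\le C_f\,|e^{\zeta z_0}|\sum_{\gamma\in\Gamma}(C_1e^{-R})^{\|\gamma\|}<\infty ,$$
and this part can be rotated to $e^{-i\varphi}$.

We have shown that
$$J(ie^{-i\theta},F_\upsilon)=J(ie^{-i\alpha},F_\sigma)+J(e^{-i\varphi},F_\upsilon-F_\sigma).$$
The mirror-image argument gives
$$J(-ie^{-i\theta},F_\upsilon)=J(-ie^{-i\beta},F_\tau)+J(e^{-i\varphi},F_\upsilon-F_\tau).$$
Subtracting, we obtain $\Phi_\upsilon(\zeta)=\Psi(\zeta)$. ∎

### 5.1 Near the origin

Put $\rho_0=\min_{\gamma\in S}|Z(\gamma)|/\sqrt2$. Lemma 4 applies to every sector of opening $\pi/2$, with $L=\rho_0$. So the $\Phi_\sigma^f$ define one continuous function $\Phi^f$ on $|\zeta|<\rho_0$. It is holomorphic away from $0$, hence also at $0$, and it vanishes at $0$. Write
$$\Phi^f(\zeta)=\sum_{n\ge0}c_n\frac{\zeta^{n+1}}{(n+1)!}.$$

By (8), (9) and Watson's lemma, $F^f_\sigma(1/t)\sim\sum c_nt^n$ on closed subsectors of $|\arg t-\theta|<\pi/2$. We have $s_j(t)=y_{\sigma_j}(1/t)$ for small $t\in U_j$. So all the $f(s_j(t))$ have the same expansion $\tilde f=\sum c_nt^n$, and
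$$\hat f=(\Phi^f)''.$$

### 5.2 Near any other point

Fix $\omega\neq0$, with argument $\theta$. By the support property there is $\epsilon\in(0,\pi/2)$ such that no $\gamma\in S$ satisfies both $|Z(\gamma)|\le3|\omega|$ and $0<|\arg Z(\gamma)-\theta|\le\epsilon$.

Apply Lemma 4 with $L=2|\omega|$ to the pairs $(\theta^+,(\theta+\epsilon)^+)$ and $((\theta-\epsilon)^-,\theta^-)$. This gives triangles $K_\pm$ on the two sides of the ray. It also gives functions $\Phi^f_\pm$ on them, with boundary values $\Phi^f_{\theta^\pm}$ on the ray.

Choose a disc $D$ centred at $\omega$, of radius less than $\rho_0$ and independent of $f$. We require that, for every $\eta\in\Lambda_\theta$ with $|\eta|<|\omega|$,

- the disc $D-\eta$ lies in the interior of $K_+\cup K_-$;
- it contains no point of $\Lambda$, except possibly its centre.

The ray cuts $D$ into halves $D_\pm\subset K_\pm$. Define
$$\Psi^f_\pm(\zeta)=\begin{cases}\Phi^f_\pm(\zeta)&\text{on }D_\pm,\\[1ex] \displaystyle\sum_{\eta\in\Lambda_\theta,\ |\eta|<|\omega|}\Phi_\mp^{T^\eta_\pm f}(\zeta-\eta)&\text{on }D_\mp .\end{cases}\tag{11}$$

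By (10), the two expressions agree on the part of the diameter where $|\zeta|\le|\omega|$. On the rest of the diameter, the first minus the second is $\Phi^{T^\omega_\pm f}(\zeta-\omega)$. This function is holomorphic on $D$ and vanishes at $\omega$. Morera's theorem therefore gives
$$\Psi^f_\pm(\zeta)=\mp\,\Phi^{T^\omega_\pm f}(\zeta-\omega)\,\frac{\log(\zeta-\omega)}{2\pi i}+(\text{holomorphic on }D),\tag{12}$$
where $\arg(\zeta-\omega)\in[\theta,\theta+2\pi]$. If $\omega\notin\Lambda$, then $T^\omega_\pm=0$ and both $\Psi^f_\pm$ are holomorphic on $D$.

It follows that at any $\zeta\notin\Lambda$, for either side $\upsilon$ of $\arg\zeta$, there is a unique holomorphic germ that agrees with $\Phi^f_\upsilon$ along the ray. Call these the *principal germs* of $f$ at $\zeta$. We need two properties of them.

**(P1)** Every principal germ of $f$ at a point of $D\setminus\Lambda$ is a branch of $\Psi^f_+$ or of $\Psi^f_-$.

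Indeed, inside $D_\pm$ both principal germs equal $\Phi^f_\pm$, by Lemma 4. On the diameter they are the continuations of $\Phi^f_\pm$ from $D_\pm$.

**(P2)** Suppose $\omega\notin\Lambda$. The continuation of a principal germ at $\omega$ to a point $\zeta\in D$ is a finite sum of germs $P(\cdot-\eta)$. Here $\eta\in\Lambda_\theta$, $|\eta|<|\omega|$, and $P$ is a principal germ at $\zeta-\eta$ of some element of $\mathcal O$.

This is formula (11). Note that $\omega-\eta\notin\Lambda$, because $\Lambda_\theta$ is a monoid. So $D-\eta$ does not meet $\Lambda$.

## 6. Proof of Theorem A

### Parts 1 and 2

For $\eta\in\bigcup_L\Omega_L$, let $m(\eta)$ be the least $L$ with $\eta\in\Omega_L$. The function $m$ is subadditive, and $m(\eta)=|\eta|$ on $\Lambda$.

A *term at $\zeta$ with centre $\eta$* is a germ $P(\cdot-\eta)$, where $P$ is a principal germ at $\zeta-\eta$ of an element of $\mathcal O$. Its *cost* is $m(\eta)+|\zeta-\eta|$. We prove the following statement for $0<\ell\le L$.

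> $(*)_\ell$: The germ $\Phi^f$ continues along $p|_{[0,\ell]}$. The result is a finite sum of terms at $p(\ell)$, each of cost at most $\ell$.

For small $\ell$ this holds with a single term, of centre $0$.

*Going forward.* Assume $(*)_\ell$, and consider a term with centre $\eta$. Apply (P2) at $\omega=p(\ell)-\eta$. For $\ell'$ slightly larger than $\ell$, the term continues to a sum of terms at $p(\ell')$. Their centres are $\eta+\eta'$, where $\eta'\in\Lambda$ lies on the segment $[0,\omega)$. Their costs are at most
$$m(\eta)+|\eta'|+|\omega-\eta'|+|p(\ell')-p(\ell)|\ \le\ m(\eta)+|\omega|+(\ell'-\ell)\ \le\ \ell'.$$
So $(*)_{\ell'}$ holds.

*Passing to a limit.* Assume $(*)_\ell$ for all $\ell<\ell_*$, and put $\zeta_*=p(\ell_*)$. Since $p$ is $1$-Lipschitz, every centre that occurs lies in the finite set
$$E=\{\eta:\ m(\eta)+|\zeta_*-\eta|\le\ell_*\}.$$
Choose a disc $D_*$ around $\zeta_*$ such that, for each $\eta\in E$, the translate $D_*-\eta$ lies in the disc attached to $\zeta_*-\eta$ in §5.1 or §5.2. Choose $\ell<\ell_*$ with $p([\ell,\ell_*])\subset D_*$.

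By (P1), (12) and §5.1, the germ at time $\ell$ is a branch of
$$h(\zeta)\log(\zeta-\zeta_*)+k(\zeta),$$
where $h$ and $k$ are holomorphic on $D_*$ and $h(\zeta_*)=0$. Its second derivative has the form (1).

Suppose now that $\zeta_*\notin\Omega_{\ell_*}$. Then $\zeta_*-\eta\notin\Lambda$ for every $\eta\in E$, since otherwise
$$m(\zeta_*)\le m(\eta)+|\zeta_*-\eta|\le\ell_*.$$
So each term extends holomorphically to $D_*$, as a translate of some $\Psi_\pm$. Its germ at $\zeta_*$ is a term with the same centre, and it has cost at most $\ell_*$. This proves $(*)_{\ell_*}$.

The two steps together give $(*)_L$, which proves part 1. The first half of the limit step, with $\ell_*=L$, proves part 2. Since $\Omega_\ell\subset\Omega_L$ and $\Omega_L$ is finite, $\tilde f$ is resurgent.

### Part 3

A path that follows $[0,\omega)$ on its right can be taken inside $K_-$. The continuation of $\Phi^f$ along it is $\Phi^f_-$, whose singularity at $\omega$ is given by (12).

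If $h(\xi)=\sum b_n\xi^{n+1}/(n+1)!$, then
$$(h\log\xi)''=h''\log\xi+b_0/\xi+\text{holomorphic}.$$
Hence
$$\Delta^+_\omega\tilde f=\widetilde{T^\omega_-f}.$$
This holds for all $f\in\mathcal O$, and the operators $T_-^\omega$ preserve $\mathcal O$. So the map $f\mapsto\tilde f$ intertwines each product of the $T^\omega_-$ on a ray with the same product of the $\Delta^+_\omega$.

The $T^\omega_-$ are the coefficients of $\exp X_\theta$. Taking logarithms gives the formula in part 3.

### Part 4

Let
$$\Sigma=\mathbb C\setminus\bigcup_{\gamma\in S}[1,\infty)\,Z(\gamma).$$
This set is open, because only finitely many of the cuts meet any bounded region. At points of $\Sigma$, only $\eta=0$ contributes to (10). By §5, the functions $\Phi^f_\sigma$ therefore define a single holomorphic function $\Phi^f$ on $\Sigma$. It satisfies (8).

Call $\theta$ *good* if, for some $\kappa>0$, its angular distance from $\arg Z(\gamma)$ is at least $\kappa e^{-|Z(\gamma)|}$ for all $\gamma\in S$.

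A direction that is not good either equals some $\arg Z(\gamma)$, or lies within $e^{-|Z(\gamma)|}$ of $\arg Z(\gamma)$ for infinitely many $\gamma\in S$. By the support property, $\sum_{\gamma\in S}e^{-\nu|Z(\gamma)|}<\infty$ for every $\nu>0$. So these directions form a set of Hausdorff dimension zero.

Let $\theta$ be good, and let $\zeta=\rho e^{i\theta}$ with $\rho\ge1$. A cut that comes within distance $1$ of $\zeta$ has $|Z(\gamma)|\le\rho+1$. Hence $\Sigma$ contains a disc of radius $\kappa'e^{-\rho}$ around $\zeta$, with $\kappa'>0$ independent of $\rho$.

By (8) and Cauchy's inequality, $(\Phi^f)'$ and $(\Phi^f)''$ are $O(e^{(R+2)\rho})$ along the ray. For $\mathrm{Re}(e^{i\theta}z)>R+2$ we may therefore integrate (9) by parts twice:
$$F^f_{\theta^+}(z)=c_0+\int_0^{e^{i\theta}\infty}e^{-\zeta z}\hat f(\zeta)\,d\zeta .$$
By Lemma 3, this is part 4. ∎

## 7. Existence of sections

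We prove Theorem B by smoothing the jumps, as in [CLM, Fa]. Here the resulting Maurer–Cartan element is convergent.

Take $\theta_j=j\pi/2$ and $\sigma_j=\theta_j^+$ for $j\in\mathbb Z/4$. Put
$$U_j=\{0<|t|<\rho,\ |\arg t-\theta_j|<\pi/3\}.$$
The overlap $W_j=U_j\cap U_{j+1}$ is the sector $\pi/6<\arg t-\theta_j<\pi/3$. By (4), on $W_j\times B_{2r}$ we have
$$G_j(t,y):=G_{\sigma_j\sigma_{j+1}}(1/t,y)=y+O(e^{-c/|t|})$$
for some $c>0$.

On $W_j$ choose a smooth function $\chi$ of $\arg t$ that equals $1$ near the lower edge and $0$ near the upper edge. Put
$$Q_t(y)=y+\chi\cdot(G_j(t,y)-y).$$
For small $\rho$, the inverse $Q_t^{-1}$ is defined on $B_r$. Define
$$\mu(t,w)=(\partial_{\bar t}Q_t)\big(Q_t^{-1}(w)\big)$$
on the $W_j$, and $\mu=0$ elsewhere. Then $\mu$ is smooth and is holomorphic in $w$. Both $\mu$ and $\partial_w\mu$ are $O(|t|^n)$ for every $n$, uniformly on the closure of $B_{r/2}$.

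Consider the equation
$$w(t)=h(t)+\frac{t^k}{\pi}\iint_{|u|<\rho}\frac{\mu(u,w(u))}{u^k\,(t-u)}\,dA(u).$$
For small $\rho$, its right side is a contraction on the space of continuous maps from $\{|t|\le\rho\}$ to the closure of $B_{r/2}$. Let $w$ be the fixed point.

The Cauchy transform of a bounded function is Hölder, and the Cauchy transform of a Hölder function is $C^1$ in the interior. So $w$ is $C^1$ on the open disc. It satisfies
$$\partial_{\bar t}w=\mu(t,w),\qquad w=h+O(t^k).$$

Define $s_j$ to be $Q_t^{-1}(w)$ on $W_{j-1}$, to be $G_j(t,Q_t^{-1}(w))$ on $W_j$, and to be $w$ on the rest of $U_j$. These formulas agree near the edges, by the choice of $\chi$. The chain rule gives $\partial_{\bar t}s_j=0$. By construction $s_j=G_j(t,s_{j+1})$ on $W_j$, and $s_j-w$ is exponentially small. This is the required section. ∎

**Holomorphic pairs.** The form $\mu\,d\bar t$ is $\bar\partial$-closed and has zero bracket with itself, so it solves the Maurer–Cartan equation. For data of 2d–4d type, use the coordinates $(\log x,v)$. Then $Q_t$ is linear in $v$, and $\mu$ is the sum of a vector field along $\mathbb T$ and an endomorphism of $\mathbb C^d$. Thus $\mu\,d\bar t$ is a convergent deformation of a holomorphic pair: the product of a disc with an open subset of $\mathbb T$, carrying the trivial bundle of rank $d$.

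Now keep the four formal gluing maps fixed and vary $Z$ slightly. The contraction depends holomorphically on $Z$, and so do the Taylor coefficients of its fixed point. By §3.2, these are the Taylor coefficients of sections for the nearby stability data. The series is therefore holomorphic in $Z$ across all nearby walls, while by Theorem A its alien derivatives jump according to the 2d–4d wall-crossing formula.
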